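\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\D}{\Delta}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\dw}{e_{DW}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{\textbf{Freezing of the Domain Wall in the Easy-Axis\\ Heisenberg-Ising Spin-$\frac12$ Chain}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long time limit of the XXZ spin-1/2 chain on $\bZ$, started from a domain wall, for every anisotropy $\D>1$. The wall emits finitely many bound states of magnons and leaves behind a kink ground state at a random position. A double Bethe Ansatz sum, evaluated as an Izergin-Korepin determinant, shows that the emitted bound states form a determinantal point process. This gives asymptotic completeness in the kink sector, and Fredholm determinant formulas for the stationary state and for the law of the transferred magnetization. As $\D\downarrow1$ the stationary profile does not approach the soliton of the Landau-Lifshitz equation, contrary to a conjecture of Misguich, Pavloff and Pasquier. It approaches an average of solitons whose position is a sum over the zeros of a Gaussian power series.
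\end{abstract}

\section{Introduction}
Let $H$ be the Hamiltonian of the XXZ spin-1/2 chain on $\bZ$, and let $\dw$ be the state with up-spins at $x\le0$ and down-spins at $x\ge1$. We study
\[ \Psi(t)=e^{-\mi tH}\dw\qquad\text{as } t\to\infty \]
in the easy-axis regime.\footnote{For $\D<-1$ the spins $\sigma^3_x$ have the same joint law as for $|\D|$. To see this, rotate every second spin about the third axis and take complex conjugates.} Throughout,
\[ \D=\cosh\eta,\quad \eta>0,\qquad q=e^{-\eta},\qquad (q^2)_k=\prod_{j=1}^k(1-q^{2j}). \]
In simulations the wall widens a little and then freezes \cite{GKSS,MPP}. Mossel and Caux \cite{MC} found that the return probability tends to $(q^2)_\infty^2$. The freezing is usually attributed to the kink ground states $\omega_m$, $m\in\bZ$, of $-H$ \cite{ASW,GW,KN}. The wall, however, has more energy than a kink. To our knowledge it was not known whether the state near the origin converges, or what the limit is. We answer both questions.

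The method comes from Saenz, Tracy and Widom \cite{STW}, who studied the outermost up-spin. Squaring a Bethe wave function led them to a \textit{double sum} over the permutation group. They collapsed it to an Izergin-Korepin determinant \cite{Iz,Ko} with an identity of Cantini, Colomo and Pronko \cite{CCP}. We apply this step to the Gram matrix of the vectors that transfer matrices produce from $\dw$. The determinant then gives the joint law of all the conserved quantities.

\subsection{Droplets and the Stationary State}
A bound state of $n$ magnons, or \textit{droplet}, is labelled by a point $w$ on the circle $|w|=q^n$. It moves to the right if $\im w>0$ and to the left if $\im w<0$. In Theorem 1 we identify the spectral measure of $\dw$ with a determinantal point process on these circles. In Theorem 2 we show that every state in the sector of $\dw$ resolves into a kink and freely moving droplets. Conservation of magnetization then locates the kink. For the wall itself the outcome is the following.

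\medskip
\textsc{Theorem 3.} For every observable $\mathcal O$ involving finitely many sites,
\[ \lim_{t\to\infty}\langle\Psi(t),\mathcal O\,\Psi(t)\rangle=\sum_{m\in\bZ}p_m\,\omega_m(\mathcal O),\qquad \sum_{m\in\bZ}p_m\,a^m=G(a^{-1},a)\quad(|a|=1), \]
where
\be G(a,b)=(q^2)_\infty\det\left(\delta_{jk}+s_{jk}\,\frac{a\,q^{j+k}}{1-a\,q^{j+k}}+(\delta_{jk}-s_{jk})\,\frac{b\,q^{j+k}}{1-b\,q^{j+k}}\right)_{j,k\ge1}\label{G}\ee
and $s_{jk}=\frac{\sin(\pi(j-k)/2)}{\pi(j-k)}$, $s_{jj}=\frac12$.

\medskip
Theorem 4 gives the limiting law of the number of up-spins to the right of the origin, and shows that all its moments converge.

For finitely many magnons, completeness of the Bethe states is treated in \cite{BT,BG,BCPS}. Droplet energies in the presence of a kink were found in \cite{NSS}. St\'ephan \cite{St1,St2} used the Izergin-Korepin determinant to compute transition amplitudes from $\dw$. His Fredholm determinant for the return amplitude is the characteristic function of the total energy of our point process. Recently Krajnik \cite{Kr} obtained a Fredholm determinant for the number of up-spins beyond a sufficiently fast ray $x=vt$. These works do not describe the state that remains near the origin.

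\subsection{The Isotropic Limit and a Conjecture}
In the classical Landau-Lifshitz equation a narrow wall relaxes to a static soliton \cite{GMI}. Near $\D=1$ this soliton is $-\tanh(\eta x)$ in our units. Misguich, Pavloff and Pasquier \cite[\S3 and \S6]{MPP} conjectured that the classical equation becomes quantitatively exact at long times as $\D\to1$. In particular they predicted that the two stationary profiles agree.

Theorem 5 shows that the profiles do not agree. If $t\to\infty$ and then $\D\downarrow1$, the quantum profile is asymptotic to
\[ -\bE\tanh(\eta x-Y),\qquad Y=\sum_{w}\sgn(\im w)\log|w|. \]
The sum is over the zeros in the unit disc of a power series with independent standard complex Gaussian coefficients. The variance of $Y$ is $\pi^2/48+7\zeta(3)/(2\pi^2)$. In root mean square, the quantum wall is about $1.33$ times as wide as the classical one.

\section{XXZ Hamiltonian in the Kink Sector}
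We identify a spin configuration with its set $X\subset\bZ$ of up-spins, also called particles. We allow the sets that contain all sufficiently negative integers and no sufficiently positive ones. Each can be written uniquely as
\[ X=\{m+\lambda_i-i+1:\ i\ge1\}, \]
where $m\in\bZ$ is the \textit{charge} and $\lambda$ is a partition. Put $|X|=\sum_i\lambda_i$. Let $\cH_m$ be the Hilbert space with orthonormal basis $e_X$, $X$ of charge $m$, and let $\cH=\bigoplus_m\cH_m$. The vector $\dw\in\cH_0$ corresponds to the empty partition. The Hamiltonian is
\[ H=\sum_{x\in\bZ}h_{x,x+1},\qquad h_{x,x+1}=\sigma_x^+\sigma_{x+1}^-+\sigma_x^-\sigma_{x+1}^++\frac\D2\,(\sigma^3_x\sigma^3_{x+1}-1). \]
Each $h_{x,x+1}$ annihilates parallel spins. The operator $H$ changes $|X|$ by at most one, and $X$ has $O(1+|X|^{1/2})$ antiparallel bonds. So the finitely supported vectors are analytic vectors, and $H$ is essentially self-adjoint on them.

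The \textit{transferred magnetization} is $N(X)=\#\{x\in X:x\ge1\}$.

\subsection{Kinks}
Define
\[ \kappa_m=(q^2)_\infty^{1/2}\sum_{X\text{ of charge }m}q^{|X|}e_X,\qquad \omega_m(\mathcal O)=\langle\kappa_m,\mathcal O\kappa_m\rangle. \]
Every $X$ has one more bond $\uparrow\downarrow$ than bonds $\downarrow\uparrow$. Since $q^{\pm1}-\D=\mp\sinh\eta$, this gives $H\kappa_m=-\sinh\eta\;\kappa_m$.

Let $\rho(x)$ be the probability that $x\in X$ in the state $\kappa_0$. Then $\omega_m(\sigma_x^3)=2\rho(x-m)-1$. Adding a particle at $x+1$ to a configuration of charge $0$ raises $|X|$ by $x$. Moving a particle one step to the right raises $|X|$ by one. These two facts give
\be \rho(x)=q^{2x}\bigl(1-\rho(x+1)\bigr),\qquad 0\le\rho(x)-\rho(x+1)\le1-q^2.\label{rho}\ee
Hence $\rho(x)=\sum_{k\ge1}(-1)^{k-1}q^{k(k-1)+2kx}$ and, uniformly in $x$,
\be 2\rho(x)-1=-\tanh(\eta x)+O(\eta).\label{tanh}\ee

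A configuration of charge $m$ with $N=k$ has $k-m$ holes in $x\le0$. The smallest one has $|X|=k(k-m)$. The others arise by moving these particles to the right and these holes to the left. So
\be \omega_m(\mathbf 1_{N=k})=\frac{(q^2)_\infty\;q^{2k(k-m)}}{(q^2)_k\,(q^2)_{k-m}},\qquad k\ge\max(0,m).\label{durfee}\ee

\subsection{Droplets}
We recall Bethe's bound states in a convenient parametrization. Put
\[ z(u)=\frac{q(1-u)}{1-q^2u},\qquad U(\xi,\xi')=\frac{1+\xi\xi'-2\D\xi}{\xi'-\xi},\qquad \varepsilon(\xi)=\xi+\xi^{-1}-2\D. \]
Direct calculation gives
\be U\bigl(z(u),z(y)\bigr)=\frac{u-q^2y}{q\,(u-y)},\qquad \varepsilon\bigl(z(y)\bigr)=2\sinh\eta\left(\frac1{1-y}-\frac1{1-q^2y}\right).\label{Uz}\ee
Let $\Lambda$ be the set of non-real points $w=q^ne^{\mi\varphi}$, $n\ge1$. We call $n=n(w)$ the \textit{size} of $w$, and set
\[ \xi_j=z\bigl(q^{2j-2}/\bar w\bigr),\qquad j=1,\dots,n. \]
These numbers are finite, nonzero and distinct, and $U(\xi_{j+1},\xi_j)=0$. The last relation is the Bethe boundary condition (see \cite[\S3]{STW}) for the single product
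\[ \psi_w(x_1,\dots,x_n)=\gamma_w\prod_j\xi_j^{x_j}=\gamma_w\,r_0^{x_1}\prod_{k=1}^{n-1}r_k^{\,x_{k+1}-x_k},\qquad r_k=\frac{q^{n-k}-q^ke^{\mi\varphi}}{1-q^ne^{\mi\varphi}}. \]
So $\psi_w$ solves the eigenvalue equation of $H$ for up-spins $x_1<\dots<x_n$ in a sea of down-spins.

We have $1-|r_k|^2=(1-q^{2k})(1-q^{2n-2k})/|1-w|^2$. Thus $\psi_w$ decays exponentially in the gaps, and $r_0=e^{\mi p}$, where the momentum $p$ is a smooth coordinate on the circle $|w|=q^n$. We choose $\gamma_w>0$ so that $|\psi_w|^2$ sums to one over the gaps. Then $f\mapsto\int f(w)\psi_w\,dp/2\pi$ is an isometry on $L^2(\Lambda,dp/2\pi)$.

By (\ref{Uz}) the sum $\sum_j\varepsilon(\xi_j)$ telescopes. Using $1-w=(1-q^{2n})/(1-q^ne^{\mi p})$, we find the energy and the velocity
\[ E(w)=-2\sinh\eta\,\frac{\cosh n\eta-\cos p}{\sinh n\eta},\qquad v(w)=\frac{dE}{dp}=-\frac{2\sinh\eta\,\sin p}{\sinh n\eta}. \]
In particular $|v(w)|\le2$, and $v(w)$ has the sign of $\im w$. Reversing all spins gives droplets of down-spins in a sea of up-spins.

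\section{Bethe Ansatz for the Row Operators $\Theta(u)$}
\subsection{Definition}
A \textit{carrier}, which holds at most one particle, sweeps the lattice from left to right. In a pair $|cd\rangle$ let $c$ be the occupation of the carrier and $d$ that of the current site. With $z=z(u)$, the step at one site fixes $|00\rangle$ and $|11\rangle$, and sends
\be |10\rangle\mapsto z|10\rangle+(1-qz)|01\rangle,\qquad |01\rangle\mapsto z|01\rangle+(1-z/q)|10\rangle.\label{step}\ee
Here $1-qz=(1-q^2)/(1-q^2u)$ and $1-z/q=u(1-qz)$. One checks that the step is unitary for $|u|=1$, and that $|z|\le1/\D<1$ for $|u|\le1$.

Let $T_I(u)$ be the product of the steps over a finite interval $I$. Define
\[ \langle e_Y,\Theta(u)e_X\rangle=\langle 0,Y\cap I\,|\,T_I(u)\,|\,1,X\cap I\rangle \]
for any sufficiently large $I$. This operator raises the charge by one. For finite sets $X,Y$ we define $\Theta_0(u)$ in the same way, with the carrier empty at both ends. The two exchange weights in (\ref{step}) enter $\Theta_0(u)$ only through their product. So $\Theta_0(u)$ also describes a full carrier crossing finitely many down-spins in a sea of up-spins.

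Up to a scalar, $\Theta(u)$ is a row of the six-vertex model with anisotropy $\D$. We use two standard facts about such rows \cite{KBI,BP}. First, the $\Theta(u)$ commute. (A matrix element of a product involves only finitely many sites.) Second, with $\xi_i=z(u_i)$,
\be \Theta(u_1)\cdots\Theta(u_n)\dw=\prod_i(1-q\xi_i)\sum_{1\le x_1<\dots<x_n}F_x(\xi)\;e_{(-\infty,0]\cup\{x_1,\dots,x_n\}},\label{bethe}\ee
where $F_x$ is the polynomial
\[ F_x(\xi)=\sum_{\sigma\in\cS_n}\ \prod_{i<j}U(\xi_{\sigma(i)},\xi_{\sigma(j)})\ \prod_i\xi_{\sigma(i)}^{x_i-1}. \]

A sweep in which every step is an exchange is the shift $X\mapsto X+1$. Comparing total displacements with this sweep, we find for any sweep from $X$ to $Y$ that
\be |Y|-|X|=\#\{\text{steps }|10\rangle\to|10\rangle\}-\#\{\text{steps }|01\rangle\to|01\rangle\}.\label{count}\ee

\subsection{Action on kinks and droplets}
\textsc{Lemma 3.1.} Let $|u|=1$. Then $\Theta(u)$ is unitary on $\cH$, and $\Theta(1)$ is the shift. Moreover,
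\[ \Theta(u)\kappa_m=\kappa_{m+1},\qquad \Theta_0(u)\psi_w=\beta_u(w)\psi_w,\qquad \beta_u(w)=-e^{-\mi\varphi}\,\frac{u-w}{1-\bar wu}. \]

\begin{proof}
Apply the unitary $T_I(u)$ to a finitely supported vector and a full carrier. Beyond the last particle, the amplitude for the carrier to remain full is multiplied by $z$ at each site. Letting $I$ grow shows that $\Theta(u)$ is an isometry. The same argument, run from right to left with the adjoint steps, applies to $\Theta(u)^*$. At $u=1$ we have $z=0$, which gives the shift.

For the kink we use the stochastic weights of Gwa and Spohn \cite{GS}. Replace the two diagonal weights $z$ in (\ref{step}) by $qz$ and $z/q$, respectively. The weights leaving each state now add up to one. By (\ref{count}) and $|qz|<1$,
\[ \sum_Yq^{|Y|-|X|}\langle e_Y,\Theta(u)e_X\rangle=1. \]
This says that $\Theta(u)^*\kappa_{m+1}=\kappa_m$.

For the droplet, first take a complex $u$ with $|z|<\min_j|\xi_j|$. Use (\ref{bethe}) with the $n+1$ variables $z,\xi_1,\dots,\xi_n$, the row $z$ acting last. Consider the coefficient at the positions $1,y_1+L,\dots,y_n+L$.

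If site $1$ is empty before the last sweep, the carrier unloads there and then acts as $\Theta_0(u)$. If site $1$ is occupied, the carrier remains full for $L+O(1)$ steps. The terms of the second kind are $O\bigl((|z|/\min|\xi_j|)^L\prod|\xi_j|^L\bigr)$. Divide by $\prod\xi_j^L$ and let $L\to\infty$. In the sum over $\cS_{n+1}$, only the terms with $z$ at position $1$ survive. We obtain
\[ \sum_x\langle e_y,\Theta_0(u)e_x\rangle F_x(\xi)=\prod_jU(z,\xi_j)\;F_y(\xi). \]
Since $U(\xi_{j+1},\xi_j)=0$, only the identity permutation contributes to $F_x(\xi)$, which is a nonzero multiple of $\psi_w(x)$. By (\ref{Uz}) the product telescopes to $\beta_u(w)$. As $\psi_w$ is bounded, both sides are analytic in the disc $|u|<1/q$, where $|z|<1$. So the identity holds for $|u|=1$.
\end{proof}

\subsection{Action on the domain wall}
For $|u|=1$ put $\tau(u)=\Theta(1)^{-1}\Theta(u)$. These are commuting unitary operators on $\cH_0$.

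\medskip
\textsc{Lemma 3.2.} The vectors $\tau(u_1)\cdots\tau(u_n)\dw$, with $n\ge0$ and $|u_i|=1$, span a dense subspace of $\cH_0$.

\begin{proof}
The configurations $X$ in (\ref{bethe}) are those of charge $n$ whose partition $\lambda$ has at most $n$ parts. Let $c_X(\xi)$ be the coefficient of $e_X$. By (\ref{count}), each sequence of sweeps leading to $X$ carries at least $|X|$ factors $\xi_i$. It also carries at most $n^2$ exchange weights. Hence
\be |c_X(\xi)|\le C_n(1+|X|)^{n^2}\max_i|\xi_i|^{|X|}\qquad(|\xi_i|\le1).\label{cX}\ee
There are exactly $|X|$ factors when no step $|01\rangle\to|01\rangle$ occurs. In that case each sweep adds a horizontal strip to $\lambda$. So the part of $c_X$ of lowest degree is the Schur polynomial $s_\lambda(\xi)$.

Suppose that $\sum_X f_Xe_X$, summed over these $X$, is orthogonal to all vectors (\ref{bethe}) with $|u_i|=1$. By (\ref{cX}), $\sum\bar f_Xc_X(\xi)$ is analytic in the unit polydisc. It vanishes on a product of circles, hence identically. Schur polynomials are linearly independent, so induction on $|X|$ gives $f=0$. Now apply $\Theta(1)^{-n}$ and let $n\to\infty$.
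\end{proof}

\section{Spectral Measure of the Domain Wall}
\subsection{The double sum}
The scalar product of two vectors (\ref{bethe}) is a double sum over $\cS_n$ of geometric series. Once the series are summed, Proposition 6 of \cite{CCP}, in the form recorded in \cite[\S4.1]{STW}, states that for $|\xi_i|,|\zeta_j|<1$
\be \sum_{1\le x_1<\dots<x_n}F_x(\xi)F_x(\zeta)=\frac{\prod_{i,j}(\xi_i+\zeta_j-2\D\xi_i\zeta_j)}{\prod_{i<j}(\xi_j-\xi_i)(\zeta_j-\zeta_i)}\,\det\left(\frac1{(1-\xi_i\zeta_j)(\xi_i+\zeta_j-2\D\xi_i\zeta_j)}\right).\label{CCP}\ee
For $\xi=z(u)$, $\zeta=z(y)$ and $d=(1-q^2)/\bigl((1-q^2u)(1-q^2y)\bigr)$ we have
\[ 1-\xi\zeta=d\,(1-q^2uy),\qquad \xi+\zeta-2\D\xi\zeta=qd\,(1-uy),\qquad \xi-\zeta=qd\,(y-u). \]
Define
\[ S(u,u')=\frac1{1-u\bar u'},\qquad K(u,u')=\frac{1-q^2}{(1-u\bar u')(1-q^2u\bar u')}=\sum_{j\ge1}(1-q^{2j})(u\bar u')^{j-1}. \]
Substitute into (\ref{CCP}) and use Cauchy's determinant. For distinct $u_i$ and distinct $u_j'$ in the open unit disc, we obtain
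\be \bigl\langle\Theta(u_1')\cdots\Theta(u_n')\dw,\ \Theta(u_1)\cdots\Theta(u_n)\dw\bigr\rangle=\frac{\det K(u_i,u_j')}{\det S(u_i,u_j')}.\label{gram}\ee

\subsection{A determinantal point process}
Let $\mu$ be the measure on $\Lambda$ that equals $q^{2n}d\varphi/2\pi$ on the circle $|w|=q^n$. The monomials $w^{j-1}$, $j\ge1$, are orthogonal in $L^2(\mu)$, with squared norms $\mu_j=q^{2j}/(1-q^{2j})$. Let $\cW$ be the space of finite subsets $\bw$ of $\Lambda$. On the subsets with $k$ points, $k\ge0$, put
\be d\bP=\frac{(q^2)_\infty}{k!}\,\det\bigl(S(w_i,w_j)\bigr)_{i,j=1}^k\;d\mu(w_1)\cdots d\mu(w_k).\label{P}\ee
The density is positive, so $\bP$ has the same null sets as Lebesgue measure on $\cW$. Attach to $\bw$ the Blaschke product
\[ B(u)=\prod_{w\in\bw}\frac{u-w}{1-\bar wu},\qquad b_u(\bw)=\frac{B(u)}{B(1)}. \]

Form the matrix of $S$ with rows indexed by $u_1,\dots,u_n,\bw$ and columns by $u_1',\dots,u_n',\bw$. By Cauchy's formula its determinant is
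\[ \det S(u_i,u_j')\;\det S(w_i,w_j)\;\prod_iB(u_i)\overline{B(u_i')}. \]
We can also expand it by the Cauchy-Binet formula. For a finite set $J$ of positive integers let $\alpha_J(u)=\det(u_i^{j-1})_{i,\,j\in J}$. The determinant is then $\sum_J\alpha_J(u,\bw)\overline{\alpha_J(u',\bw)}$. Expand each factor along the rows belonging to $\bw$, and use
\[ \frac1{k!}\int\alpha_J\,\overline{\alpha_{J'}}\,d\mu^{\otimes k}=\delta_{JJ'}\prod_{j\in J}\mu_j. \]
Summing over $k$ gives
\[ \det S(u_i,u_j')\int\prod_iB(u_i)\overline{B(u_i')}\,d\bP=(q^2)_\infty\sum_{|J|=n}\alpha_J(u)\overline{\alpha_J(u')}\prod_{j\notin J}(1+\mu_j). \]
Since $1+\mu_j=(1-q^{2j})^{-1}$, the right side is $\det K(u_i,u_j')$. The case $n=0$ shows that $\bP$ is a probability measure. The case $u_i=u_i'\in\Lambda$ shows that it is determinantal, with kernel $K$ relative to $\mu$.

Compare this with (\ref{gram}) and let the points tend to the unit circle, which is permitted by (\ref{cX}). We obtain
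\[ \bigl\langle\tau(u_1')\cdots\tau(u_n')\dw,\ \tau(u_1)\cdots\tau(u_n)\dw\bigr\rangle=\bE\prod_ib_{u_i}\overline{b_{u_i'}}. \]
Since $\tau(1)=1$ and $b_1=1$, this covers all mixed moments. So there is an isometry that sends each polynomial in the $\tau(u)^{\pm1}$, applied to $\dw$, to the same polynomial in the $b_u^{\pm1}$. Its domain is dense by Lemma 3.2. Countably many of the $b_u$ determine $\bw$, so they generate the Borel sets of $\cW$, and the range is dense too. This proves

\medskip
\textsc{Theorem 1.} There is a unitary map $\cU:\cH_0\to L^2(\cW,\bP)$ such that $\cU\dw=1$ and $\cU\tau(u)\cU^{-1}$ is multiplication by $b_u$ for all $|u|=1$.

\medskip
For a unit vector $\psi\in\cH_0$ we write $d\bP_\psi=|\cU\psi|^2d\bP$. For $\psi=\dw$ this is $\bP$. The Cauchy-Binet expansion also gives, for a bounded function $g$ on $\Lambda$,
\be \bE\prod_{w\in\bw}g(w)=(q^2)_\infty\det\left(\delta_{jk}+\sum_{n\ge1}q^{n(j+k)}\int_0^{2\pi}g(q^ne^{\mi\varphi})\,e^{\mi(j-k)\varphi}\,\frac{d\varphi}{2\pi}\right)_{j,k\ge1}.\label{mult}\ee

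\noindent Remarks:
\begin{itemize}
\item The use of Cauchy's determinant together with Blaschke products follows Peres and Vir\'ag \cite{PV}. Cauchy determinants indexed by bound states also occur in the Plancherel measures of \cite{BCPS}.
\item So far $\bw$ is only a spectral label. In the next section we show that it lists the droplets that are emitted.
\end{itemize}

\section{Scattering}
\subsection{Separated states}
Fix $\delta>0$. For $i\in\bZ$ and $t>0$ define
\[ \Lambda_i=\{w\in\Lambda:\ |v(w)-2i\delta|<\delta\},\qquad I_i(t)=\bZ\cap\bigl((2i-1)\delta t,\ (2i+1)\delta t\bigr]. \]
Only finitely many $\Lambda_i$ are nonempty. Let $\cW_\delta$ consist of the sets $\bw\subset\bigcup_{i\ne0}\Lambda_i$ with at most one point in each $\Lambda_i$. Let $\nu$ be the measure on $\cW_\delta$ given by $dp/2\pi$ for each point. Then
\[ \cK_\delta:=L^2(\cW_\delta,\nu)=\bigotimes_{i\ne0}\bigl(\bC\oplus L^2(\Lambda_i)\bigr). \]
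On $\cW$ we define
\[ M_\pm=\sum_{w\in\bw,\ \pm\im w>0}n(w),\qquad D=M_--M_+,\qquad \cE=-\sinh\eta+\sum_{w\in\bw}E(w). \]

Call $f=\bigotimes f_i$ \textit{elementary} if each $f_i$ is either $1\in\bC$, or a smooth function with compact support in the part of $\Lambda_i$ lying on one circle. Such vectors span a dense subspace, and $D$ is constant on the support of each. We attach to $f$ the following solutions $\phi_i(t)$ of the Schr\"odinger equation on $\bZ$.
\begin{itemize}
\item For $i>0$ the background is the sea of down-spins. If $f_i=1$, then $\phi_i(t)$ is the background. Otherwise $\phi_i(t)=\int f_i(w)\,e^{-\mi tE(w)}\psi_w\,dp/2\pi$.
\item For $i<0$ we use the same definition with all spins reversed.
\item For $i=0$ the background is $\dw$, and $\phi_0(t)=e^{\mi t\sinh\eta}\kappa_D$.
\end{itemize}
Let $\phi_i|_I$ be the part of $\phi_i$ that agrees with the background outside $I$, regarded as a state of the spins in $I$. Define
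\[ J_\delta(t)f=\bigotimes_{i\in\bZ}\phi_i(t)|_{I_i(t)}. \]
This vector has charge $D+M_+-M_-=0$.

If the droplet size in each $\Lambda_i$ is fixed, $J_\delta(t)$ is a tensor product of contractions. Different lists of sizes have orthogonal images. So $J_\delta(t)$ extends to a contraction from $\cK_\delta$ to $\cH_0$.

We call a vector \textit{negligible} if its norm is $O(t^{-k})$ for every $k$, and write $\approx$ for equality up to a negligible vector.

\medskip
\textsc{Lemma 5.1.} Let $f$ be elementary. Consider the configurations that differ from the background outside $I_i(t)$ or at an end site of $I_i(t)$. The part of $\phi_i(t+s)$ on these configurations is negligible, uniformly in $|s|\le1$.

\begin{proof}
For $i=0$ these configurations have $|X|\ge\delta t-O(1)$, and the number of partitions grows subexponentially.

For a droplet, $\psi_w$ is $e^{\mi px_1}$ times a function of the gaps. On the support of $f_i$, this function and each of its $p$-derivatives are $O(e^{-c(x_n-x_1)})$. Choose a compact interval $V\subset((2i-1)\delta,(2i+1)\delta)$ whose interior contains the velocities of the support.

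If $x_1\notin tV$, the phase $px_1-(t+s)E$ has derivative at least $c(|x_1|+t)$ in modulus. Integration by parts bounds the amplitude by $C_k(|x_1|+t)^{-k}e^{-c(x_n-x_1)}$. If $x_1\in tV$, the configurations in question have $x_n-x_1\ge ct$. Both contributions are negligible.
\end{proof}

It follows that $\|J_\delta(t)f\|\to\|f\|$ for every $f\in\cK_\delta$.

\medskip
\textsc{Lemma 5.2.} Let $f$ be elementary and $|u|=1$. Then, uniformly in $|s|\le1$,
\begin{align}
e^{-\mi sH}J_\delta(t)f&\approx J_\delta(t)\,e^{-\mi s\cE}f\approx J_\delta(t+s)f,\label{cook}\\
\tau(u)J_\delta(t)f&\approx J_\delta(t)\,b_uf.\label{inter}
\end{align}

\begin{proof}
Write $I_i=I_i(t)$. The middle term of (\ref{cook}) is $\Phi(s)=\bigotimes_i\phi_i(t+s)|_{I_i}$. It differs from $J_\delta(t+s)f$ only in the windows, so the second relation follows from Lemma 5.1.

Restrict the Schr\"odinger equation for $\phi_i$ to $I_i$. Bonds outside $I_i$ contribute nothing, because the background spins there are parallel. The two bonds leaving $I_i$ contribute negligibly, by Lemma 5.1. So, up to a negligible error, each factor of $\Phi$ evolves by the bonds inside its own window. A bond joining two windows acts negligibly on $\Phi$, since the two backgrounds agree there. Hence $\mi\,\partial_s\Phi\approx H\Phi$, and integration in $s$ gives the first relation.

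Now let $c_i=1$ for $i\le0$ and $c_i=0$ for $i\ge1$. Put $\phi_0'=\Theta(u)\phi_0$ and $\phi_i'=\Theta_0(u)\phi_i$ for $i\ne0$. By Lemma 3.1, this replaces $\kappa_D$ by $\kappa_{D+1}$ and multiplies each droplet profile by $\beta_u$. So $\|\phi_i'\|=\|\phi_i\|$, and Lemma 5.1 applies to $\phi_i'$. The row operators are contractions, so their definition and Lemma 5.1 give
\[ \langle c_{i+1}|\,T_{I_i}(u)\,\bigl(|c_i\rangle\otimes\phi_i|_{I_i}\bigr)\approx\phi_i'|_{I_i}. \]
This component has the full norm up to a negligible error, and $T_{I_i}(u)$ is unitary. So the other component of the carrier is negligible. Passing the carrier through the windows in turn, we get
\[ \Theta(u)J_\delta(t)f\approx\bigotimes_i\phi_i'|_{I_i}. \]
Since $b_u=\prod_{w\in\bw}\beta_u(w)/\beta_1(w)$, the same argument gives the same right side for $\Theta(1)J_\delta(t)b_uf$. This proves (\ref{inter}).
\end{proof}

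\subsection{Asymptotic completeness}
We construct wave operators by Cook's method \cite{Cook}. Completeness comes from Theorem 1, which shows that the joint spectrum of the $\tau(u)$ is simple and consists of droplet configurations.

\medskip
\textsc{Theorem 2.} The operator $\cU H\cU^{-1}$ is multiplication by $\cE$. For every unit vector $\psi\in\cH_0$ and every $\delta>0$ there is $f\in\cK_\delta$ such that $|f|^2d\nu=d\bP_\psi$ on $\cW_\delta$ and
\be \lim_{t\to\infty}\bigl\|e^{-\mi tH}\psi-J_\delta(t)f\bigr\|^2=\bP_\psi(\cW\setminus\cW_\delta).\label{AC}\ee
The right side tends to zero as $\delta\to0$.

\begin{proof}
For elementary $f$, the increments of $e^{\mi tH}J_\delta(t)f$ over unit time intervals are summable, by (\ref{cook}). So the strong limit
\[ W_\delta=\lim_{t\to\infty}e^{\mi tH}J_\delta(t) \]
exists and is an isometry on $\cK_\delta$. By Lemma 5.2,
\[ e^{-\mi sH}W_\delta=W_\delta\,e^{-\mi s\cE},\qquad \tau(u)W_\delta=W_\delta\,b_u. \]
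Thus $\cU W_\delta$ commutes with multiplication by each $b_u$ and by $\bar b_u=b_u^{-1}$. By the monotone class theorem it commutes with multiplication by every bounded Borel function $h$.

Choose a strictly positive $f_0\in\cK_\delta$ and put $g_0=\cU W_\delta f_0$. Then $\cU W_\delta(hf_0)=hg_0$, and comparing norms gives $|g_0|^2d\bP=f_0^2\,d\nu$. On $\cW_\delta$ the measures $\bP$ and $\nu$ have the same null sets. So $g_0\ne0$ almost everywhere on $\cW_\delta$, and $g_0=0$ elsewhere. Hence $\cU W_\delta$ is multiplication by $g_0/f_0$, and its range is all of $L^2(\cW_\delta,\bP)$.

Take $f$ with $\cU W_\delta f=\mathbf 1_{\cW_\delta}\,\cU\psi$. Then $|f|^2d\nu=d\bP_\psi$ on $\cW_\delta$, and the limit in (\ref{AC}) is $\|\psi-W_\delta f\|^2=\bP_\psi(\cW\setminus\cW_\delta)$.

For almost every $\bw$ the finitely many velocities are nonzero and distinct. For each fixed $\delta$, almost surely none of them is an odd multiple of $\delta$. So $\bP_\psi(\cW_\delta)\to1$. In particular the ranges of the $W_\delta$ have dense union, which gives the statement about $H$.
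\end{proof}

\noindent Remarks:
\begin{itemize}
\item On $\cH_0$ the only eigenvector of $H$ is $\kappa_0$, and the rest of the spectrum is absolutely continuous. So $|\langle\dw,\Psi(t)\rangle|^2\to\bP(\bw=\emptyset)^2=(q^2)_\infty^2$, the value found in \cite{MC}.
\item The same proof works for $t\to-\infty$, with the same $\cU$ and with left and right exchanged. So the kink is transparent. A droplet of $n$ down-spins arriving from the left departs as a droplet of $n$ up-spins with the same momentum, and the kink moves $2n$ sites to the left. A transmutation of this kind was reported in \cite{GHE}.
\end{itemize}

\section{The Stationary State}
\subsection{Fredholm determinant representation}
Split $f\in\cK_\delta$ according to the droplet sizes in the sets $\Lambda_i$. For each part, $J_\delta(t)f$ is the tensor product of $\kappa_D|_{I_0(t)}$ with a state of the outer windows. These outer states are mutually orthogonal. For large $t$ a local observable $\mathcal O$ acts inside $I_0(t)$. Therefore
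\[ \langle J_\delta(t)f,\mathcal O\,J_\delta(t)f\rangle\to\int\omega_D(\mathcal O)\,|f|^2d\nu. \]
The same argument applies to a bounded function $g$ of $N$, because the windows on the right contain exactly $M_+$ particles. Now use Theorem 2 and let $\delta\to0$. For every unit vector $\psi\in\cH_0$, with $\psi(t)=e^{-\mi tH}\psi$, we obtain
\begin{align}
\lim_{t\to\infty}\langle\psi(t),\mathcal O\,\psi(t)\rangle&=\sum_m\bP_\psi(D=m)\,\omega_m(\mathcal O),\label{local}\\
\lim_{t\to\infty}\langle\psi(t),g(N)\psi(t)\rangle&=\int\omega_D\bigl(g(M_++N)\bigr)\,d\bP_\psi.\label{gN}
\end{align}

For $\psi=\dw$ we use (\ref{mult}) with $|a|,|b|\le1$, taking $g=a^{n(w)}$ in the upper half-plane and $g=b^{n(w)}$ in the lower one. We have
\[ \int_0^\pi e^{\mi(j-k)\varphi}\,\frac{d\varphi}{2\pi}=\mi^{\,j-k}s_{jk}, \]
and the factor $\mi^{\,j-k}$ is removed by a conjugation. So, with $G$ as in (\ref{G}),
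\be \bE\bigl[a^{M_+}b^{M_-}\bigr]=G(a,b).\label{MG}\ee
Together with (\ref{local}) this proves

\medskip
\textsc{Theorem 3.} For every local observable $\mathcal O$, the expectation $\langle\Psi(t),\mathcal O\Psi(t)\rangle$ converges to $\sum_mp_m\omega_m(\mathcal O)$, where $\sum_mp_ma^m=G(a^{-1},a)$ for $|a|=1$. In particular the stationary profile is
\be \mathfrak m(x):=\lim_{t\to\infty}\langle\Psi(t),\sigma_x^3\Psi(t)\rangle=\sum_mp_m\bigl(2\rho(x-m)-1\bigr).\label{profile}\ee

\subsection{Transferred magnetization}
Let $N(t)$ be a random variable with the law of $N$ in the state $\Psi(t)$. Put $M=M_++M_-$. For $a=b$ the matrix in (\ref{G}) is diagonal, so
\be \bE\,a^M=\prod_{j\ge1}\frac{1-q^{2j}}{1-a\,q^{2j}}.\label{M}\ee
As an identity of power series, this holds for $|a|<q^{-2}$.

\medskip
\textsc{Theorem 4.} There is $C=C(q)$ such that $\operatorname{Prob}(N(t)\ge k)\le Cq^{k/2}$ for all $t$ and $k$. As $t\to\infty$, $N(t)$ converges in distribution, and with all moments, to a variable $N_\infty$ with
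\[ \operatorname{Prob}(N_\infty=k)=\bE\left[\frac{(q^2)_\infty\;q^{2(k-M_+)(k-M_-)}}{(q^2)_{k-M_+}\,(q^2)_{k-M_-}}\;\mathbf 1_{k\ge\max(M_+,M_-)}\right]. \]
The law of $(M_+,M_-)$ is given by (\ref{MG}).

\begin{proof}
The limit law follows from (\ref{gN}) and (\ref{durfee}). Convergence of moments follows from the tail bound, which we now prove.

The matrix elements of $\Theta(u)$ are analytic in the closed unit disc. So $\Theta(0)$ is the average of $\Theta(1)\tau(u)$ over $|u|=1$. The average of $b_u$ is $B(0)/B(1)$, which has modulus $q^M$. Regard $M$ as an operator on $\cH_0$ through $\cU$. Then
\[ \|\Theta(0)\psi\|=\|q^M\psi\|. \]

At $u=0$ we have $z=q$, and the carrier never picks up a particle. So the nonzero matrix elements are
\[ \langle e_{X\cup\{x\}},\Theta(0)e_X\rangle=(1-q^2)\,q^{h}, \]
where $h$ is the number of holes to the left of $x$ plus the number of particles to its right. If $X$ has charge $0$ and $N(X)\ge k$, then $h\ge k$ for every $x$. Also $h\ge j$ if $x$ is the $(j+1)$st hole of $X$ from the left, or the $(j+1)$st particle of $X\cup\{x\}$ from the right. Schur's test now gives
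\[ \|q^M\mathbf 1_{N\ge k}\|=\|\Theta(0)\mathbf 1_{N\ge k}\|\le(1-q^2)\sum_{j\ge0}q^{\max(j,k)}\le(k+2)q^k. \]
Hence $\|\mathbf 1_{N\ge k}\mathbf 1_{M\le k/2}\|\le(k+2)q^{k/2}$. Since $M$ commutes with $H$,
\[ \|\mathbf 1_{N\ge k}\Psi(t)\|\le(k+2)q^{k/2}+\bP(M>k/2)^{1/2}. \]
By (\ref{M}) with $a=1/q$, the last probability is $O(q^{k/2})$.
\end{proof}

\section{The Limit $\D\downarrow1$}
Let $\mathcal Z$ be the zero set in the unit disc of $\sum_{j\ge0}g_jw^j$, where the $g_j$ are independent standard complex Gaussians. Peres and Vir\'ag \cite{PV} proved that $\mathcal Z$ is determinantal with respect to area, with kernel $\pi^{-1}\sum_{j\ge1}j\,(w\bar w')^{j-1}$. For $r<1$ put
\[ Y_r=\sum_{w\in\mathcal Z,\ |w|<r}\sgn(\im w)\log|w|. \]

\textsc{Theorem 5.} The variables $Y_r$ as $r\uparrow1$, and $\eta D$ as $\eta\downarrow0$, converge in distribution to the same variable $Y$. It has mean zero and
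\be \operatorname{Var}Y=\frac{\pi^2}{48}+\frac{7\zeta(3)}{2\pi^2}\approx0.632.\label{var}\ee
Moreover, as $\eta\downarrow0$,
\[ \sup_{x\in\bZ}\bigl|\mathfrak m(x)+\bE\tanh(\eta x-Y)\bigr|\to0,\qquad \bE N_\infty=\frac1{4\eta}\log\frac1\eta+O\Bigl(\frac1\eta\Bigr). \]

\begin{proof}
Note that $\eta D=\sum_{w\in\bw}\sgn(\im w)\log|w|$. Put $\ell=-\log|w|$ and apply (\ref{mult}) with
\[ g=\cos s\ell-\mi\,\sgn(\im w)\sin s\ell,\qquad s\in\mathbb R. \]
Absorb $(q^2)_\infty$ into the determinant by multiplying row $j$ and column $j$ by $(1-q^{2j})^{1/2}$. We get $\bE e^{\mi s\eta D}=\det(I+A)$, where
\be A_{jk}=\sqrt{a_ja_k}\int e^{-(j+k)\ell}\left(\delta_{jk}(\cos s\ell-1)+\frac{2\cdot\mathbf 1_{j-k\text{ odd}}}{\pi(j-k)}\,\sin s\ell\right)d\varrho(\ell).\label{A}\ee
Here $a_j=(1-q^{2j})/\eta$, and $\varrho$ puts mass $\eta$ at each of the points $\eta,2\eta,\dots$. By the theorem of Peres and Vir\'ag, $\bE e^{\mi sY_r}$ is given by the same formula, with $a_j=2j$ and with $\varrho$ equal to Lebesgue measure on $(-\log r,\infty)$.

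In both cases $a_j\le2j$, and $\int\ell^pe^{-a\ell}d\varrho\le Ca^{-p-1}$ for $p=1,2$ and all $a>0$, with an absolute constant $C$. Hence
\[ |A_{jj}|\le\frac{Cs^2}{j^2},\qquad |A_{jk}|\le\frac{C|s|}{(j+k)|j-k|}\quad(j\ne k). \]
The first bound is summable and the second is square summable. In both limits the entries converge to
\[ A^0_{jj}=-\frac{s^2}{4j^2+s^2},\qquad A^0_{jk}=\frac{4s\sqrt{jk}\;\mathbf 1_{j-k\text{ odd}}}{\pi(j-k)\bigl((j+k)^2+s^2\bigr)}. \]
Write $\det(I+A)=\det_2(I+A)\,e^{\operatorname{tr}A}$. The regularized determinant $\det_2$ is continuous in the Hilbert-Schmidt norm \cite{Si}. So both characteristic functions converge to
\[ \chi(s)=\det\nolimits_2(I+A^0)\,\exp\sum_jA^0_{jj}. \]
Since $\log\det_2(I+A^0)=-\frac12\operatorname{tr}(A^0)^2+O(|s|^3)$, we have $\log\chi(s)=-\frac12Vs^2+O(|s|^3)$, where
\be V=\sum_{j\ge1}\frac1{2j^2}-\frac{16}{\pi^2}\sum_{\substack{j,k\ge1\\ j-k\text{ odd}}}\frac{jk}{(j-k)^2(j+k)^4}.\label{V}\ee
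By L\'evy's theorem $\chi$ is the characteristic function of a common limit $Y$, which has mean zero and variance $V$. The sum (\ref{V}) is evaluated in Appendix A.

By (\ref{profile}) and (\ref{tanh}), $\mathfrak m(x)=-\bE\tanh(\eta x-\eta D)+O(\eta)$. The translates of $\tanh$ are uniformly bounded and uniformly Lipschitz, so the convergence of the profile is uniform.

Finally, by (\ref{gN}), $\bE N_\infty=\bE M_++\bE\sum_{x\ge1}\rho(x-D)$. By (\ref{rho}) the sum is at most $|D|+1/(2\eta)$. Expanding $\det(I+A)$ to second order in $s$, with the bounds above, gives $\bE(\eta D)^2\le C$. So the second term is $O(1/\eta)$. The measure $\bP$ is invariant under $w\mapsto\bar w$, so (\ref{M}) gives
\[ \bE M_+=\frac12\sum_{j\ge1}\frac1{e^{2\eta j}-1}=\frac1{4\eta}\log\frac1\eta+O\Bigl(\frac1\eta\Bigr).\qedhere \]
\end{proof}

The normalized slope of the classical soliton is the probability density $\frac12\operatorname{sech}^2y$, which has variance $\pi^2/12$. The normalized slope of the limiting quantum profile is the convolution of this density with the law of $Y$. It has variance $\pi^2/12+\operatorname{Var}Y$. So the quantum profile is not a translate of the soliton, and the ratio of the widths is $(1+12\operatorname{Var}Y/\pi^2)^{1/2}\approx1.33$.

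\appendix
\section{The Variance of $Y$}
In the double sum in (\ref{V}) put $a=j+k$ and $b=|j-k|$. These run over the odd integers with $0<b<a$. Each pair occurs twice, and $4jk=a^2-b^2$. So the second term of (\ref{V}) is
\[ \frac8{\pi^2}\left(\sum_{b<a}\frac1{a^2b^2}-\sum_a\frac{a-1}{2a^4}\right). \]
Over the odd positive integers, $\sum a^{-2}=\pi^2/8$, $\sum a^{-3}=7\zeta(3)/8$ and $\sum a^{-4}=\pi^4/96$. The two sums in parentheses are therefore $\pi^4/384$ and $7\zeta(3)/16-\pi^4/192$. Hence
\[ V=\frac{\pi^2}{12}-\left(\frac{\pi^2}{16}-\frac{7\zeta(3)}{2\pi^2}\right), \]
which is (\ref{var}).

\end{document}
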